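\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Ocal}{\mathcal O}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\id}{id}

\title[Ten points in the plane]{A rational surface of minimal Picard number with discrete and non-finitely generated automorphism group}
\author{Claude}
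\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give ten points of $\PP^2(\QQ)$ whose blowup has a discrete automorphism group which is not finitely generated. Its Picard number is $11$, the smallest possible value, and every larger value also occurs over $\QQ$. The automorphisms come from infinitely many Halphen pencils, indexed by solutions of a Pell equation. Only finitely many of them survive reduction modulo any given prime.
\end{abstract}
\maketitle

\section{Introduction}

The ground field is $\CC$ unless another one is named. This paper determines the Picard numbers of the smooth projective rational surfaces whose automorphism group is discrete and not finitely generated (Theorems~\ref{thm:main} and~\ref{thm:picard}).

Dinh, Oguiso, Yu and Zhou \cite{DOYZ} proved that such surfaces exist. Their examples have Picard number $19$ and depend on a transcendental number, and they asked for an example over $\overline{\QQ}$ \cite[Question~1.2]{DOYZ}. The surface below is defined over $\QQ$ and has Picard number $11$.

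Let $X$ be the blowup of $\PP^2$ at the ten points
\begin{equation}\label{eq:points}
\begin{array}{llll}
{[0:-30:1]}, & [0:-20:1], & [0:0:1], & \\
{[1:-2:1]}, & [1:1:1], & [1:-14:1], & \\
{[1:14:0]}, & [1:7:0], & [1:0:0], & \quad [25:70:7].
\end{array}
\end{equation}

\begin{theorem}\label{thm:main}
The surface $X$ satisfies
\[
\Aut^0(X)=\{\id_X\}\qquad\text{and}\qquad \Aut(X)\ \text{is not finitely generated}.
\]
All its automorphisms are defined over $\QQ$, so the same holds over every field of characteristic zero.
\end{theorem}

The number of points cannot be lowered.

\begin{theorem}\label{thm:picard}
For a positive integer $\rho$, the following are equivalent.
\begin{enumerate}
\item Some smooth projective rational surface $V$ of Picard number $\rho$ has a non-finitely generated component group $\Aut(V)/\Aut^0(V)$.
\item Some smooth projective rational surface over $\QQ$, of geometric Picard number $\rho$, has a discrete, non-finitely generated automorphism group.
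\item $\rho\ge 11$.
\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(iii) is classical, and we recall its short proof in Section~\ref{sec:proof}.

A $(-n)$-curve is a smooth rational curve of self-intersection $-n$. Automorphisms act on Picard groups by pushforward. A class and its pullback to a blowup have the same name, and so do a curve and its strict transforms.

\medskip
\noindent\textbf{Outline of the proof.}
Section~\ref{sec:prelim} introduces surfaces $X(u,v)$ depending on two parameters. Each is the blowup of nine points on three concurrent lines and of a tenth point, which is the remaining intersection of two conics. If $(u,v)$ lies on the hyperbola
\[
u^2-8uv+8v^2-7u+8v=0,
\]
then a third conic passes through the tenth point. In Section~\ref{sec:halphen} we show that this creates a Halphen pencil of index three, and that a translation along its fibers is an automorphism of $X(u,v)$.

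In Section~\ref{sec:models} we prove that moving $(u,v)$ by a vector of $3\ZZ^2$ changes the plane model but not the surface. By Pell's equation, the hyperbola contains infinitely many points of one coset of $3\ZZ^2$. Thus the single surface $X$ carries infinitely many pencils, each with its own automorphism.

If $\Aut(X)$ were finitely generated, the whole group would act on a reduction of $X$ in some characteristic $p$. That reduction has extra effective divisors, which force the parameters of our pencils to be bounded in terms of $p$. This contradiction is obtained in Section~\ref{sec:proof}.

We do not determine the group $\Aut(X)$. The construction also needs characteristic zero, so we leave the following question open.

\begin{question}
Is there a smooth projective rational surface of Picard number $11$ in positive characteristic whose automorphism group is discrete and not finitely generated?
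\end{question}

\medskip
\noindent\textbf{Brief history and current status.}
Mazur \cite{Ma} asked whether $\Aut(V)/\Aut^0(V)$ is finitely generated for every smooth projective variety $V$. Lesieutre \cite{Le} found a counterexample of dimension six. Dinh and Oguiso \cite{DO} found one of dimension two, birational to a K3 surface, and Keum and Oguiso \cite{KO} one birational to an Enriques surface. For rational surfaces, Lesieutre \cite[Remark~3]{Le} proposed blowing up a very general point of an invariant curve, and \cite{DOYZ} carries out this plan.

All these constructions blow up a center whose stabilizer is not finitely generated. That method cannot reach Picard number $11$; see Remark~\ref{rem:stabilizer}. We do borrow one idea from \cite[Section~5]{DOYZ}: a finite generating set, and hence the whole group, extends to almost all members of a family. There the family is parametrized by a curve, and here by primes.

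\medskip
\noindent\textbf{Relation to difference Painlev\'e equations.}
The period map and the changes of plane model used below are standard for anticanonical surfaces; see Looijenga \cite{Lo}, Harbourne \cite{Ha} and Sakai \cite{Sa}. In Sakai's theory, the changes of model in Section~\ref{sec:models} are steps of the difference Painlev\'e equation with symmetry $E_6^{(1)}$. It matters that the periods lie in the additive group, where a lattice can meet a curve other than a line in infinitely many points. Related Diophantine phenomena for commuting maps appear in \cite{SY}. For Halphen pencils and their translations we refer to \cite[Section~2]{CD}.

\section{Preliminaries}\label{sec:prelim}

We first recall the period map of nine points on three concurrent lines. Until the end of the proof of Lemma~\ref{lem:period}, the ground field is any algebraically closed field.

Write $(x,y)$ for the point $[x:y:1]$. Let $L_1$ and $L_2$ be the lines $x=0$ and $x=1$, and let $L_3$ be the line at infinity. They meet at $O:=[0:1:0]$. Define a coordinate $t$ on each $L_i\setminus\{O\}$ by
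\[
t(0,y):=y,\qquad t(1,y):=-y,\qquad t([1:m:0]):=m.
\]
Three such points, one on each line, are collinear exactly when their coordinates have sum zero.

Let $Y$ be the blowup of $\PP^2$ at nine distinct points $a_i,b_i,c_i\in L_i\setminus\{O\}$, $i=1,2,3$. We use the same letter for a point and for its exceptional curve, and $\ell$ for the class of a line. On $Y$, the divisor
\[
D:=L_1+L_2+L_3\sim -K_Y
\]
satisfies $D\cdot L_i=0$. So $D$ is nef, and every irreducible curve of negative self-intersection on $Y$ is a $(-1)$-curve or a $(-2)$-curve. Let $\Lambda\subset\Pic(Y)$ be the orthogonal complement of $L_1,L_2,L_3$. The \emph{period} of a class in $\Lambda$ is
\[
\phi\Bigl(d\ell+\sum_P n_PP\Bigr):=\sum_P n_P\,t(P),
\]
where $P$ runs over the nine points.

\begin{lemma}\label{lem:period}
\begin{enumerate}
\item A class $z\in\Lambda$ has trivial restriction to $D$ if and only if $\phi(z)=0$. Up to a nonzero scalar, $\phi$ depends only on $(Y,D)$ and not on the morphism to $\PP^2$.
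\item If $z\in\Lambda$ satisfies $z^2=-2$, $z\cdot\ell>0$ and $\phi(z)=0$, then $z$ is effective.
\item If $e\in\Pic(Y)$ satisfies $e^2=-1$, $e\cdot D=1$ and $e\cdot R\ge0$ for every $(-2)$-curve $R$, then $e$ is the class of a $(-1)$-curve.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The vectors $\xi_i:=\partial/\partial(1/t)$ tangent to $L_i$ at $O$ satisfy $\xi_1+\xi_2+\xi_3=0$. This relation determines them up to a common scalar. Let $\sum n_jP_j$ be a divisor on $D\setminus\{O\}$ of degree zero on each line. Its part on $L_i$ is the divisor of a unique function $\psi_i$ with $\psi_i(O)=1$, namely
\[
\psi_i=\prod_{P_j\in L_i}\bigl(1-t(P_j)/t\bigr)^{n_j}.
\]
The three functions glue to a function on $D$ regular at $O$ exactly when $\sum_i\xi_i(\psi_i)=0$. This sum equals $-\sum n_jt(P_j)$. Now represent $\ell$ by the line $y=0$, whose three points on $D$ have coordinate zero. Both assertions follow.

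(ii) The classes $-z$ and $K_Y-z$ have negative degree, so $H^2(z-D)=H^2(z)=0$. By (i), $H^1(z)$ therefore surjects onto $H^1(D,\Ocal_D)\neq0$. Since $\chi(z)=0$, we get $h^0(z)=h^1(z)\ge1$.

(iii) We have $\chi(e)=1$, and $H^2(e)=0$ because $(K_Y-e)\cdot D<0$. So $e$ is effective. Some component $\Gamma$ satisfies $e\cdot\Gamma<0$. It has negative self-intersection, so the hypothesis makes it a $(-1)$-curve. Then $(e-\Gamma)\cdot D=0$ and $(e-\Gamma)^2\ge0$. The Hodge index theorem gives $e=\Gamma+nD$, and $e^2=-1$ gives $n=0$.
\end{proof}

We return to the complex field. Put
\[
(u_0,v_0):=\Bigl(-\frac{15}{7},-\frac{10}{7}\Bigr),\qquad \Acal:=(u_0,v_0)+3\ZZ^2.
\]
Every $(u,v)\in\Acal$ satisfies
\begin{equation}\label{eq:nonresonant}
u,\quad v,\quad u-v,\quad 8v-7u\ \notin\ \tfrac12\ZZ.
\end{equation}
For $(u,v)\in\Acal$, let $Y(u,v)$ be the surface $Y$ defined by the points
\begin{equation}\label{eq:nine}
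\begin{array}{lll}
a_1=(0,u), & b_1=(0,v), & c_1=(0,0),\\
a_2=(1,u+2), & b_2=(1,v+\frac32), & c_2=(1,-1),\\
a_3=[1:1:0], & b_3=[1:\frac12:0], & c_3=[1:0:0].
\end{array}
\end{equation}
We have $\sum t(a_i)=\sum t(b_i)=-1$ and $\sum t(c_i)=1$. Hence
\begin{equation}\label{eq:phiD}
\phi(D)=1.
\end{equation}
Writing $s:=y-x$, consider the four plane curves
\begin{equation}\label{eq:curves}
\begin{aligned}
C_1&:\quad y(y-x-u)-(u+2)x=0,\\
C_2&:\quad y(y-\tfrac12x-v)-(v+\tfrac32)x=0,\\
C_3&:\quad (1-x)\,s(s-u)(s-v)+x\,(s+2)(s-u-1)(s-v-\tfrac12)=0,\\
C_4&:\quad (y-3x-u)(y-\tfrac12x-v)+(u-v+\tfrac32)x=0.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:curves}
On $Y(u,v)$, the $C_i$ are smooth rational curves with classes
\begin{equation}\label{eq:classes}
\begin{aligned}
C_1&\sim2\ell-\textstyle\sum a_i-\sum c_i, &\qquad C_2&\sim2\ell-\textstyle\sum b_i-\sum c_i,\\
C_3&\sim D+c_3-a_3, & C_4&\sim2\ell-a_1-a_2-\textstyle\sum b_i.
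\end{aligned}
\end{equation}
The $(-2)$-curves of $Y(u,v)$ are exactly $L_1,L_2,L_3,C_1,C_2,C_3$.
\end{lemma}

\begin{proof}
The lattice $\Lambda/\ZZ D$ is the complement of $A_2$ in $E_8$, so it is $E_6$. Its $72$ roots are represented by
\[
P_i-P_i'\qquad\text{and}\qquad\pm(\ell-P_1-P_2-P_3),
\]
where $P_i\ne P_i'$ belong to $\{a_i,b_i,c_i\}$. By \eqref{eq:nonresonant}, only twelve of these classes have integral period. They are $\pm(a_3-c_3)$ and those for which $(P_1,P_2,P_3)$ is one of
\[
(a_1,a_2,a_3),\quad(a_1,a_2,c_3),\quad(c_1,c_2,a_3),\quad(c_1,c_2,c_3),\quad(b_1,b_2,b_3).
\]
The sums of coordinates of these five triples are $-1,-2,2,1,-1$. This has two consequences. First, no triple $(P_1,P_2,P_3)$ is collinear. Second, by \eqref{eq:phiD}, exactly twelve classes in $\Lambda$ have square $-2$ and period zero.

Restricting \eqref{eq:curves} to the three lines shows that the conics $C_1,C_2,C_4$ pass through the points indicated in \eqref{eq:classes} and through none of the other points in \eqref{eq:nine}. They miss $O$. If one of them were singular, one of its components would contain a triple $(P_1,P_2,P_3)$. So they are smooth.

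The equation of $C_3$ has the form $(1-x)G(s)+xH(s)=0$, with $G$ and $H$ coprime by \eqref{eq:nonresonant}. So $C_3$ is irreducible. Its form of top degree is $s^2(y-\frac12x)$. Thus $C_3$ is a cubic through $b_3$ and not through $c_3$. It contains the six affine points. It has a double point at $a_3$, since its equation has degree one in $x$ when written in $x$ and $s$. This proves \eqref{eq:classes} and the smoothness of $C_3$ on $Y(u,v)$.

The curves $C_1,C_2,C_3$ form a chain of $(-2)$-curves disjoint from $D$. The twelve roots of the lattice $A_3$ which they span have period zero. Any $(-2)$-curve $R$ other than the $L_i$ is disjoint from $D$, so $\phi(R)=0$ and $R$ is one of these twelve roots. Being effective, it is a sum of curves of the chain. As $R^2<0$, it is one of them.
\end{proof}

On $Y(u,v)$ we have $C_1\cdot C_2=1$. Let $o$ be the point where these two curves meet. We define $X(u,v)$ to be the blowup of $Y(u,v)$ at $o$, and we call $E$ the exceptional curve. Thus $D=-K_{X(u,v)}+E$ in $\Pic(X(u,v))$.

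\begin{lemma}\label{lem:faithful}
Let $V$ be obtained from $X(u,v)$ by finitely many blowups. Then $\Aut(V)$ acts faithfully on $\Pic(V)$. In particular, $\Aut^0(V)$ is trivial.
\end{lemma}

\begin{proof}
An automorphism acting trivially on $\Pic(V)$ preserves each irreducible curve of negative self-intersection. It therefore descends to $\PP^2$ and fixes $a_1,c_1,a_2,c_2$. No three of these four points are collinear.
\end{proof}

\section{The Halphen pencil}\label{sec:halphen}

In this section, we construct an automorphism of $X(u,v)$ for each $(u,v)$ in the set
\[
\Hcal:=\{(u,v)\in\Acal\mid h(u,v)=0\},\qquad h:=u^2-8uv+8v^2-7u+8v.
\]

\begin{lemma}\label{lem:concurrent}
If $(u,v)\in\Hcal$, then $o$ is the point $(8v-7u,\,4v-3u)$ of the plane, and $C_4$ passes through $o$.
\end{lemma}

\begin{proof}
At this point, the left-hand sides of the equations of $C_1,C_2,C_4$ in \eqref{eq:curves} take the values $-2h$, $-\frac32h$ and $\frac32h$. By \eqref{eq:nonresonant}, the point is not on $D$, so it is none of the nine points \eqref{eq:nine}.
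\end{proof}

We have $(u_0,v_0)\in\Hcal$, and then $o=(25/7,5/7)$. Multiplying $y$ by $14$ turns the points \eqref{eq:nine} and $o$ into the points \eqref{eq:points}. Hence
\[
X=X(u_0,v_0).
\]

Fix $(u,v)\in\Hcal$. Let $S$ be obtained from $X(u,v)$ by contracting the curve $c_3$. So $S$ is the blowup of $\PP^2$ at the nine points
\[
a_1,\ a_2,\ a_3,\ b_1,\ b_2,\ b_3,\ c_1,\ c_2,\ o.
\]

\begin{lemma}\label{lem:pencil}
On $S$, the divisor $F:=C_1+C_2+C_3+C_4$ is a cycle of four $(-2)$-curves and belongs to $|-3K_S|$. It is a fiber of a relatively minimal genus one fibration $S\to\PP^1$.
\end{lemma}

\begin{proof}
The three conics pass through $o$. The cubic $C_3$ does not, since it is disjoint from $C_1$ on $Y(u,v)$. From \eqref{eq:classes} we find on $S$ that $C_i^2=-2$ and
\[
C_1\cdot C_2=C_2\cdot C_3=C_3\cdot C_4=C_4\cdot C_1=1,\qquad C_1\cdot C_3=C_2\cdot C_4=0.
\]
The plane curve $F$ has degree nine and multiplicity three at each of the nine points. So $F\sim-3K_S$.

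Choose $B\in|-K_S|$, which is possible because a cubic passes through any nine points. We have $B\cdot C_i=0$ for all $i$. If $B$ met the connected curve $F$, it would contain it, and its degree is too small for that. So $F$ and $3B$ span a pencil without base points. Its fibers are connected because $F$ is reduced and connected. The canonical class has degree zero on every component of a fiber. Hence the general fiber has genus one and no fiber contains a $(-1)$-curve.
\end{proof}

\begin{proposition}\label{prop:auto}
For every $(u,v)\in\Hcal$, there is an automorphism $g$ of $X(u,v)$ which preserves the curves $C_2$, $C_3$ and $c_3$ and satisfies $gD\neq D$ in the Picard group.
\end{proposition}

\begin{proof}
Let $z\in\Pic(S)$ be orthogonal to $C_1,\dots,C_4$. It has degree zero on the generic fiber, so it defines a translation $\tau_z$ of that fiber, with $\tau_z(P)\sim P+z$. By relative minimality, $\tau_z$ extends to an automorphism of $S$.

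This automorphism preserves each $C_i$. Indeed, let $\sigma$ be a local analytic section through a point of $C_i$ which is smooth on $F$. The restriction of $\Ocal(\sigma+z)$ to $F$ has degree one on $C_i$ and degree zero on the other components. So it has $h^0=1$ and $h^1=0$, and its nonzero section vanishes at a single smooth point of $F$, lying on $C_i$. This section extends to a neighborhood of $F$, where its divisor is $\tau_z(\sigma)$.

Consequently $\tau_z$ fixes the point $C_1\cap C_2$ of $S$, which is the image of $c_3$. It lifts to an automorphism of $X(u,v)$ preserving $C_2$, $C_3$ and $c_3$. Since $D=-K_{X(u,v)}+E$, it remains to find $z$ with $\tau_z(E)\ne E$.

Suppose that there is none. As $E\cdot F=3$, we have $\tau_z(E)\sim E+3z$ on the generic fiber. So $3z$ is the class of a divisor supported on fibers, for every $z$ as above.

We work in the lattice $K_S^\perp/\ZZ K_S\simeq E_8$. The components of $F$ span a sublattice $A_3$. The classes $z$ fill its orthogonal complement, which is $D_5$. Each other reducible fiber spans an irreducible root lattice whose rank is one less than its number of components, and irreducible fibers contribute nothing. Let $R\subset D_5$ be the orthogonal sum of these root lattices. Our assumption says that $3D_5\subset R$. The only root sublattices of rank five in $D_5$ are $D_5$ and $A_3\oplus A_1\oplus A_1$, and the latter has index two. Thus $R=D_5$, and some fiber other than $F$ consists of six $(-2)$-curves.

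Since $E\cdot F=3$, at least three of these six curves are disjoint from $E$. They are also disjoint from $F$, which contains the image of $c_3$. They therefore give three $(-2)$-curves on $Y(u,v)$ which miss $c_3$ and differ from $C_1,C_2,C_3$. By Lemma~\ref{lem:curves}, the only such curves are $L_1$ and $L_2$. This is a contradiction.
\end{proof}

\section{The family of plane models}\label{sec:models}

In this section, we show that all the surfaces $X(u,v)$ are isomorphic to $X$ and that $\Hcal$ is infinite. We set
\[
Y:=Y(u_0,v_0),\qquad r:=a_1-c_1\in\Lambda.
\]
Thus $r^2=-2$ and $\phi(r)=u_0$.

\begin{lemma}\label{lem:models}
For every $(u,v)\in\Acal$, there is an isomorphism $X(u,v)\to X$ which respects the class $D$ and the curves $E$, $C_2$, $C_3$. It sends $c_3$ to a $(-1)$-curve $\Gamma$ on $X$ with
\[
\Gamma\cdot D=1,\qquad\Gamma\cdot r=u_0-u.
\]
\end{lemma}

\begin{proof}
Since $(u,v)-(u_0,v_0)\in3\ZZ^2$, there are integers $m,n,k$ with
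\[
m+n+k=0,\qquad m-k=u-u_0,\qquad n-k=v-v_0.
\]
Put
\[
\gamma:=m(a_1-a_2)+n(b_1-b_2)+k(c_1-c_2)\in\Pic(Y).
\]
By Lemma~\ref{lem:curves}, $\gamma$ is orthogonal to all six $(-2)$-curves of $Y$, and hence to $D$. Its square is even. The formula
\[
T(z):=z+(z\cdot D)\gamma-\Bigl(z\cdot\gamma+\tfrac12\gamma^2\,(z\cdot D)\Bigr)D
\]
defines an isometry of $\Pic(Y)$ which fixes $D$ and the class of each $(-2)$-curve.

By Lemma~\ref{lem:period}\,(iii), the nine classes $T(a_i),T(b_i),T(c_i)$ are those of pairwise disjoint $(-1)$-curves. Contracting them gives a second morphism $Y\to\PP^2$, with line class $T(\ell)$. Each contracted curve meets $D$ transversally at one smooth point, and $T$ fixes each $L_i$. So $D$ is mapped isomorphically onto three concurrent lines. Let $a_i',b_i',c_i'$ be the new centers; they lie on the image of $L_i$.

Choose coordinates in which the three lines are those of Section~\ref{sec:prelim}. We can still substitute $y\mapsto\lambda y+\mu x+\nu$. This multiplies $t$ by $\lambda$ and then adds $\nu$, $-\mu-\nu$, $\mu$ on the three lines respectively. By Lemma~\ref{lem:period}\,(i), we can arrange that the period map of the new model is $\phi$ and that $t(c_1')=t(c_3')=0$. Then, for $P_i\in\{a_i,b_i,c_i\}$,
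\begin{gather*}
t(P_1')=\phi\bigl(T(P_1-c_1)\bigr),\qquad t(P_3')=\phi\bigl(T(P_3-c_3)\bigr),\\
t(P_2')=-\phi\bigl(T(\ell-c_1-P_2-c_3)\bigr).
\end{gather*}
For $z\in\Lambda$, formula \eqref{eq:phiD} gives $\phi(T(z))=\phi(z)-z\cdot\gamma$. We obtain
\[
\begin{array}{lll}
t(a_1')=u, & t(b_1')=v, & t(c_1')=0,\\
t(a_2')=-u-2, & t(b_2')=-v-\frac32, & t(c_2')=1,\\
t(a_3')=1, & t(b_3')=\frac12, & t(c_3')=0.
\end{array}
\]
These are the points \eqref{eq:nine}. We have thus found an isomorphism $Y(u,v)\to Y$ acting as $T$ in the standard bases. It respects $D,C_1,C_2,C_3$, and hence $o$. So it lifts to an isomorphism $X(u,v)\to X$ respecting $E$.

By Lemma~\ref{lem:curves}, the curves $C_1$ and $C_2$ of $Y(u,v)$ meet $c_3$. They do so at distinct points, because the two conics are not tangent at $c_3$: their tangent lines there are $y=-(u+2)$ and $y=-(2v+3)$, and $u-2v\notin\ZZ$ on $\Acal$. So $o\notin c_3$, and the image $\Gamma$ of $c_3$ is a $(-1)$-curve of class $T(c_3)$. Finally $\Gamma\cdot D=1$ and $\Gamma\cdot r=\gamma\cdot r=k-m=u_0-u$.
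\end{proof}

\begin{lemma}\label{lem:pell}
The coordinate $u$ is unbounded on $\Hcal$.
\end{lemma}

\begin{proof}
Put $U:=2u-8v-7$ and $W:=4v+5$. Then
\[
4h=U^2-2W^2+1.
\]
The point $(u_0,v_0)$ corresponds to $U+W\sqrt2=\alpha$, where $\alpha:=(1-5\sqrt2)/7$ has norm $-1$. Let $\varepsilon$ be a positive power of $3+2\sqrt2$ congruent to $1$ modulo $84\,\ZZ[\sqrt2]$. The numbers $\alpha\varepsilon^j$, $j\in\ZZ$, are distinct and have norm $-1$, so they give distinct zeros of $h$. Moreover $\alpha\varepsilon^j-\alpha\in12\,\ZZ[\sqrt2]$. This gives $v-v_0\in3\ZZ$ and $u-u_0\in6\ZZ$.

Hence $\Hcal$ is infinite. Each value of $u$ occurs at most twice and lies in $u_0+3\ZZ$, so $u$ is unbounded.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:picard}}\label{sec:proof}

We treat all Picard numbers at once. Put $X_{11}:=X$, and let $X_{12}$ be the blowup of $X$ at the point $C_2\cap C_3$. For $\rho\ge12$, let $X_{\rho+1}$ be the blowup of $X_\rho$ at the point where $C_2$ meets the last exceptional curve. The surface $X_\rho$ is defined over $\QQ$ and has Picard number $\rho$. Every automorphism of $X$ preserving $C_2$ and $C_3$ lifts to it.

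\begin{lemma}\label{lem:reduction}
If $\Aut(X_\rho)$ is finitely generated, there is a prime number $p$ such that
\[
|gD\cdot r|\le p\,(gD\cdot D)\qquad\text{for all }g\in\Aut(X_\rho).
\]
\end{lemma}

\begin{proof}
We spread out $X_\rho$ and a finite generating set over a finitely generated subring $A\subset\CC$ containing $1/14$. Enlarging $A$, we may assume that the model is an iterated blowup of $\PP^2_A$ along sections, that the first nine sections are disjoint, and that the generators extend to automorphisms of the model. Then every element of $\Aut(X_\rho)$ extends.

Let $\bar X$ be a geometric fiber over a closed point, and let $p$ be its characteristic. The line class and the total exceptional classes identify $\Pic(\bar X)$ with $\Pic(X_\rho)$. This identification respects the action of $\Aut(X_\rho)$, because intersection numbers are constant in the family.

The surface $\bar X$ dominates the reduction $\bar Y$ of $Y$, which is a surface of the kind considered in Lemma~\ref{lem:period}. In particular $D$ is nef on $\bar X$, and so is $gD$ for every $g\in\Aut(X_\rho)$.

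On $\bar Y$ we have $\phi(D)=1$, and $\phi(r)=u_0$ lies in the prime field. So there are integers $n_+,n_-$ between $1$ and $p$ such that
\[
\phi(n_+D+r)=\phi(n_-D-r)=0.
\]
Both classes have square $-2$ and positive degree. By Lemma~\ref{lem:period}\,(ii), they are effective on $\bar Y$, and hence on $\bar X$. Intersecting them with the nef class $gD$ gives the inequality.
\end{proof}

\begin{proposition}\label{prop:nonfg}
For every $\rho\ge11$, the group $\Aut(X_\rho)$ is not finitely generated.
\end{proposition}

\begin{proof}
Assume that it is, and let $p$ be given by Lemma~\ref{lem:reduction}. Take $(u,v)\in\Hcal$. By Proposition~\ref{prop:auto} and Lemma~\ref{lem:models}, the surface $X$ has an automorphism $g$ which preserves $C_2$, $C_3$ and $\Gamma$, and which moves $D$. It lifts to $X_\rho$. It fixes the class
\[
f:=-K_X+\Gamma=D-E+\Gamma,
\]
for which
\[
f^2=0,\qquad f\cdot D=1,\qquad f\cdot r=u_0-u.
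\]
Thus $D$ and $f$ span a hyperbolic plane in $\Pic(X)$, whose orthogonal complement is negative definite. Since $gD\cdot f=1$, we can write
\[
gD=D+nf+w,\qquad n:=gD\cdot D,\qquad w\cdot D=w\cdot f=0.
\]
From $(gD)^2=0$ we get $w^2=-2n$. As $gD\ne D$, it follows that $n\ge1$.

The classes $w$ and $r$ lie in $D^\perp$, where the intersection form is negative semidefinite. Therefore $(w\cdot r)^2\le w^2r^2=4n$, and so $|w\cdot r|\le2n$. Lemma~\ref{lem:reduction} now yields
\[
pn\ge|gD\cdot r|=|n(u_0-u)+w\cdot r|\ge n\,|u-u_0|-2n.
\]
Hence $|u-u_0|\le p+2$ for all $(u,v)\in\Hcal$, contrary to Lemma~\ref{lem:pell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first assertion is Lemma~\ref{lem:faithful} together with Proposition~\ref{prop:nonfg}.

The automorphism group scheme of $X$ over $\QQ$ has trivial identity component, so it is \'etale and all complex automorphisms are defined over $\overline{\QQ}$. The Picard group has a basis defined over $\QQ$. As in \cite[Section~5]{DOYZ}, an automorphism and its Galois conjugates then act in the same way on $\Pic(X)$, and they coincide by Lemma~\ref{lem:faithful}. So the group scheme is constant, and it has the same points over every field of characteristic zero. This argument applies equally to each $X_\rho$.
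\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:picard}]
The surfaces $X_\rho$ show that (iii) implies (ii), by Lemma~\ref{lem:faithful} and Proposition~\ref{prop:nonfg}. It is clear that (ii) implies (i).

Let $V$ be a smooth projective rational surface with $\rho\le10$. The automorphisms acting trivially on $\Pic(V)$ preserve an ample class, so they form an algebraic group with finitely many components. It therefore suffices to show that the image $G$ of $\Aut(V)$ in $O(\Pic(V))$ is finitely generated.

The group $G$ fixes the nonzero class $K_V$, and $K_V^2=10-\rho\ge0$. If $K_V^2>0$, then $K_V^\perp$ is negative definite and $G$ is finite. If $K_V^2=0$, then $G$ acts through a finite group on the negative definite lattice $K_V^\perp/(\QQ K_V\cap\Pic(V))$. The kernel of this action is a group of unitriangular integer matrices, so it is finitely generated. Hence (i) implies (iii).
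\end{proof}

\begin{remark}\label{rem:stabilizer}
The stabilizer in $\Aut(X)$ of any $(-1)$-curve $\Gamma$ fixes the nonzero isotropic class $\Gamma-K_X$. By the last argument and Lemma~\ref{lem:faithful}, it is finitely generated. So the failure of finite generation for $X$ does not come from the stabilizer of a point on a smaller smooth surface.
\end{remark}

\end{document}
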